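# Arithmetic $\mathcal D$-modules associated with overconvergent isocrystals. The singular and constructible cases

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal P$ be a smooth formal scheme over a complete discrete valuation ring of mixed characteristic. We construct an equivalence between the derived category of constructible isocrystals on $\mathcal P$ and the category of complexes of arithmetic $\mathcal D$-modules that are devissable in overconvergent isocrystals. No Frobenius structure and no condition on exponents is assumed. For any closed subscheme $X$ and any divisor $T$ of the special fibre, it embeds the isocrystals on $X\setminus T$ overconvergent along $T$ fully faithfully in $D^b_{\rm coh}(\mathcal D^\dagger_{\mathcal P}({}^\dagger T)_{\mathbb Q})$, and it identifies the higher Ext groups with rigid cohomology. We describe the essential image of this embedding and prove its commutation with inverse images, tensor products and duality.

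## Introduction

Let $\mathcal V$ be a complete discrete valuation ring of mixed characteristic $(0,p)$, with perfect residue field $k$ and fraction field $K$. Let $\mathcal P$ be a smooth formal $\mathcal V$-scheme, $X$ a closed subscheme of its special fibre $P$, $T$ a divisor of $P$, and $Y=X\setminus T$.

For $X=P$, Berthelot embedded the category $\mathrm{Isoc}^\dagger(Y,X/K)$ of overconvergent isocrystals in that of coherent $\mathcal D^\dagger_{\mathcal P}({}^\dagger T)_{\mathbb Q}$-modules [Be96b, 4.4]. Caro obtained such a fully faithful functor $\mathrm{sp}_{X\hookrightarrow\mathcal P,T,+}$ for $X$ smooth [Ca09, 2.5.10], and later for $Y$ smooth [Ca11]. The complexes built from these modules along a stratification are his *devissable* complexes [Ca15]. They form a full subcategory of Berthelot's category $\underrightarrow{LD}^b_{\mathbb Q,\rm qc}(\widehat{\mathcal D}^{(\bullet)}_{\mathcal P})$.

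Beyond smooth $Y$, the comparison theorems for these categories assume a Frobenius structure. Abe treated isocrystals of Frobenius type on singular varieties [Ab19, §3]. Le Stum defined constructible isocrystals, conjectured a correspondence with arithmetic $\mathcal D$-modules in the presence of Frobenius, and proved it on curves [LS14, LS16]. Abe and Lazda defined a specialization functor on all constructible isocrystals and compared it with Caro's on objects of Frobenius type [AL22]. The closest result to ours is Lazda's equivalence between constructible complexes of Frobenius type and overholonomic complexes of Frobenius type [La23]. In another framework, Qin relates solid overconvergent crystals to solid arithmetic $\mathcal D$-modules, without a precise comparison with Caro's categories [Qi26].

Without Frobenius, an overconvergent isocrystal need not be coherent over $\mathcal D^\dagger_{\mathcal P,\mathbb Q}$, and its cohomology may have infinite dimension. We show that the correspondence nevertheless holds.

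**Theorem A.** *There is an equivalence of triangulated categories $\mathrm{Sp}$ from the derived category $D^b_{\rm cons}(\mathcal P)$ of constructible isocrystals to the category of devissable complexes on $\mathcal P$. It commutes with tensor products, inverse images and local cohomology. The complex of sheaves underlying $\mathrm{Sp}\,F$ is $R\mathrm{sp}_*F$.*

**Theorem B.** *Let $X$ be arbitrary and let $E,E'\in\mathrm{Isoc}^\dagger(Y,X/K)$.*

1. *$\mathrm{Sp}\,E$ belongs to $D^b_{\rm coh}(\mathcal D^\dagger_{\mathcal P}({}^\dagger T)_{\mathbb Q})$, is overcoherent, and has support in $X$.*
2. *$\mathrm{Hom}(\mathrm{Sp}\,E,\mathrm{Sp}\,E'[i])=H^i_{\rm rig}((Y,X)/K,E^\vee\otimes E')$ for all $i$. In particular $\mathrm{Sp}$ is fully faithful.*
3. *A coherent complex with support in $X$ is in the essential image if and only if it satisfies the $\mathcal O$-coherence condition $(*)$ of 4.2.1.*
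4. *$\mathrm{Sp}$ commutes with Frobenius, and $\mathbb D_T(\mathrm{Sp}\,E)\simeq\mathrm{Sp}(E^\vee)\otimes\mathbb D_T(R\underline\Gamma^\dagger_Y\mathcal O_{\mathcal P})$.*
5. *If $X$ is smooth of codimension $c$ and $T\cap X$ is a divisor of $X$, then $\mathrm{Sp}\,E[c]\simeq\mathrm{sp}_{X\hookrightarrow\mathcal P,T,+}E$.*

In Theorem A, morphisms are those of Berthelot's category of inductive systems. For non-coherent objects we do not claim that they agree with morphisms of abstract $\mathcal D^\dagger_{\mathcal P,\mathbb Q}$-modules. In Theorem B they are the usual morphisms of complexes of $\mathcal D^\dagger_{\mathcal P}({}^\dagger T)_{\mathbb Q}$-modules.

The first part sets up the rigidification functor $\rho$, a completed inverse image under specialization. This construction is taken from [La23], where it is attributed to Abe. We prove the properties that we use.

In the second part we construct $\mathrm{Sp}$ as the inverse of $\rho$. The key point is that $\rho$ is bijective on morphisms from a constructible object to *any* quasi-coherent complex. We first prove this for $\mathcal O$-linear morphisms, by interleaving two towers of Laurent domains, and then restore the connection with the Spencer resolution. The interleaving is in the spirit of the treatment of nuclear objects in [CS22]. No finiteness of cohomology is used.

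The third part treats inverse images and the comparison with the smooth case. The fourth treats coherence, the essential image and duality. Alterations are used only there.

## Notations

Formal schemes are smooth, separated and quasi-compact over $\mathcal V$, and $\pi$ is a uniformizer. The generic fibre $\mathcal P_K$ is viewed as an adic space. For a sheaf $F$ and a locally closed subset $W$, we write $F_W$ for $F|_W$ extended by zero.

Tubes are as in [La23, §1]. They are stable under specialization, the tube of a closed subscheme is open, and $j^\dagger F=F_{]Y[}$ on $]X[$. An overconvergent isocrystal $E$ on a locally closed $Y\subset P$ is thus a finite locally free $\mathcal O_{]Y[}$-module with an integrable connection whose Taylor series comes from an isomorphism $\epsilon:p_2^*E\to p_1^*E$ on $]Y[_{\mathcal P^2}$. Its extension by zero to $\mathcal P_K$ is denoted $E_!$.

The objects of $D^b_{\rm cons}(\mathcal P)\subset D^b(\mathcal D_{\mathcal P_K})$ are the complexes whose cohomology sheaves are constructible isocrystals [LS16, La23]. These sheaves restrict to overconvergent isocrystals on the strata of a stratification, and $D^b_{\rm cons}(\mathcal P)$ is the triangulated subcategory generated by the $E_!$.

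Put $L(\mathcal P)=\underrightarrow{LD}^b_{\mathbb Q,\rm qc}(\widehat{\mathcal D}^{(\bullet)}_{\mathcal P})$. The functor $\varinjlim$ passes to the limit over the level and inverts $p$. We use the following known results. For (R1)–(R4), see [Be02, §§3–4], [Ca09, 2.1], [Ca12] and [Ca15, §§1–2].

**(R1)** The completed derived tensor product over $\mathcal O_{\mathcal P}$, written $\otimes$, makes $L(\mathcal P)$ symmetric monoidal. The completed inverse image $f^*=f^![\dim P-\dim P']$ under $f:\mathcal P'\to\mathcal P$ is monoidal, and $f_+(f^*M\otimes N)\simeq M\otimes f_+N$. Morphisms $f,f'$ with the same reduction give transitive isomorphisms $\tau_{f,f'}:f'^*\to f^*$, compatible with composition. Hence $f_0^*$ is defined for every $f_0:P'\to P$.

**(R2)** For $Y$ locally closed, the local cohomology functor $\Gamma^\dagger_Y=R\underline\Gamma^\dagger_Y$ is the tensor product with $\mathbf 1_Y=\Gamma^\dagger_Y\mathcal O_{\mathcal P}$. It commutes with $f^*$ and $f_+$ and has the usual localization and Mayer–Vietoris triangles. Its essential image $L_Y(\mathcal P)$ is monoidal with unit $\mathbf 1_Y$. If $X=V(f_1,\dots,f_r)$, then
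$$\mathbf 1_X^{(m)}=\bigotimes_i\big[\mathcal O_{\mathcal P}\to\mathcal O_{\mathcal P}\langle u\rangle/(f_i^{p^{m+1}}u-p)\big].$$
For a closed immersion $u:\mathfrak X\to\mathcal P$, one has $u_+u^!\simeq\Gamma^\dagger_X$.

**(R3)** For a divisor $T$, one has $\underrightarrow{LD}^b_{\mathbb Q,\rm qc}(\widehat{\mathcal D}^{(\bullet)}_{\mathcal P}(T))\simeq L_{P\setminus T}(\mathcal P)$. The functor $\varinjlim$ identifies its (over)coherent objects with the (over)coherent complexes of $\mathcal D^\dagger_{\mathcal P}({}^\dagger T)_{\mathbb Q}$-modules. We call them *$T$-(over)coherent*. They are perfect [NH07].

A $T$-coherent module which vanishes outside $T$ is zero [Be96b, 4.3.12]. Consequently a $T$-coherent complex with support in $X$ lies in $L_{X\setminus T}(\mathcal P)$. A $T$-coherent module which is $\mathcal O_{\mathbb Q}$-coherent outside $T$ is $\mathcal O_{\mathcal P}({}^\dagger T)_{\mathbb Q}$-coherent (Berthelot; see [Ca09, 2.5.11]).

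**(R4)** Overcoherence is local on $\mathcal P$ and stable under cones, direct summands and local cohomology. If $f^{-1}(T)$ is a divisor, it is stable under $f^*$, and under $f_+$ for $f$ proper. For $X$ smooth, $\mathrm{sp}_{X\hookrightarrow\mathcal P,T,+}E$ is $T$-overcoherent [Ca06, 6.1.4].

**(R5)** Let $\mathcal P$ be affine, let $f:\widehat{\mathbb P}^n_{\mathcal P}\to\mathcal P$ be the projection, and let $X'\subset\mathbb P^n_P$ be a smooth alteration of an integral $X$. Suppose it is finite étale over a smooth dense open $Y_1=X\setminus T_1$, where $T_1$ is a divisor. Then $\mathbf 1_{Y_1}$ is a direct summand of $f_+\Gamma^\dagger_{X'}f^!\mathbf 1_{Y_1}$ ([Ca06, 6.3.1]; see also [Ca11]).

## 1. Rigidification of quasi-coherent complexes

### 1.1. Inductive systems: the affine case

**1.1.1.** An object of $L(\mathcal P)$ is a bounded complex $M=(M^{(m)})$ of inductive systems of $\widehat{\mathcal D}^{(m)}_{\mathcal P}$-modules, each $M^{(m)}$ being derived $\pi$-complete and quasi-coherent modulo $\pi$. By [Be02, 4.2],
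$$\mathrm{Hom}(M,N)=\varinjlim_{\lambda,\chi}\mathrm{Hom}_{D^b}(M,\chi^*\lambda^*N).$$
Here $\lambda,\chi:\mathbb N\to\mathbb N$ are increasing and $\lambda\ge\mathrm{id}$. At level $m$, the canonical map $N\to\chi^*\lambda^*N$ is $p^{\chi(m)}$ times the transition map $N^{(m)}\to N^{(\lambda(m))}$.

Replacing every $\widehat{\mathcal D}^{(m)}_{\mathcal P}$ by $\mathcal O_{\mathcal P}$ defines a category $L_{\mathcal O}(\mathcal P)$. Unless otherwise stated, this chapter applies to both categories. A single complex is regarded as a constant system.

In the rest of 1.1, let $\mathcal P=\mathrm{Spf}\,A$. Derived global sections identify these categories with their analogues made of derived complete modules over $\widehat D^{(m)}$ or $A$, because the adjunction maps are isomorphisms modulo $\pi$. Since $A$ is regular of finite dimension, completed tensor products over $A$ have uniformly bounded amplitude.

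The next lemma is the usual Baire argument; compare [Bh19] and [Ca12, 3.5].

**Lemma 1.1.2.** *If $\varinjlim_m H^i(M^{(m)})_{\mathbb Q}=0$ for all $i$, then $M=0$.*

*Proof.* By truncation we may assume that $M$ is a system of derived complete modules. Fix $m$, and let $K_n$ be the kernel of $p^n$ times the transition map $M^{(m)}\to M^{(n)}$. Then $M^{(m)}=\bigcup K_n$.

Write $M^{(m)}$ as a quotient of a completed free $\mathcal V$-module $B$, and let $B_n$ be the inverse image of $K_n$. By Baire's theorem, the closure of some $B_n$ contains some $\pi^rB$. Hence $\pi^rB\subset B_n+\pi^{r+1}B$. The derived complete module $\pi^r(M^{(m)}/K_n)$ is therefore $\pi$-divisible, so it is zero.

Thus $K_n=M^{(m)}$ for large $n$. It follows that the invertible morphism $M\to\chi^*\lambda^*M$ is zero for suitable $\lambda,\chi$. ∎

Call a morphism of bounded derived complete complexes an *isogeny* if it is a quasi-isomorphism after inverting $p$. By the lemma, its cone is killed by a power of $p$. So it is invertible in $D^b\otimes\mathbb Q$ and remains an isogeny after completed tensor products.

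A sequence of objects is *bounded* if it is represented by systems with cohomology in a common finite interval.

**Lemma 1.1.3.** *A bounded sequence $(M_n)$ has a coproduct, namely the system $m\mapsto\bigoplus_{n\le m}M_n^{(m)}$.*

*Proof.* Replace $M_n^{(m)}$ by $0$ for $m<n$. By 1.1.2 this does not change $M_n$, and the displayed system becomes the direct sum in $D^b$. The group $\mathrm{Hom}_{D^b}(M_n,N')$ now depends only on the levels $m\ge n$ of $N'$.

Given pairs $(\lambda_n,\chi_n)$, put $\lambda(m)=\max_{n\le m}\lambda_n(m)$ and $\chi(m)=\max_{n\le m}\chi_n(m)$. This pair dominates $(\lambda_n,\chi_n)$ at the levels $m\ge n$. Hence the limit over $(\lambda,\chi)$ commutes with the product over $n$. ∎

In particular, bounded sequences of morphisms have homotopy colimits.

### 1.2. Construction of $\rho$

**1.2.1.** Let $q:\mathcal Y\to\mathcal P_K$ be a morphism from a smooth rigid space. Evaluating an injective resolution of $M$ on the affine opens $\mathfrak U\subset\mathcal P$ gives a complex of presheaves of inductive systems, with bounded cohomology. Let $Q$ be a bounded above projective resolution of it. The terms of $Q^{(m)}(\mathfrak U)$ are flat over $\mathcal O(\mathfrak U)$.

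Define $\rho_{\mathcal Y}M$ to be the sheafification of
$$V\longmapsto\varinjlim_{m,\ \mathfrak U_K\supset q(V)}\big(\mathcal O(V)^\circ\,\widehat\otimes_{\mathcal O(\mathfrak U)}\,Q^{(m)}(\mathfrak U)\big)_{\mathbb Q},$$
where $V$ runs over the sufficiently small affinoid opens of $\mathcal Y$. When $q$ is the identity we write $\rho M$.

By the derived Nakayama lemma, $Q$ can be replaced by any bounded above termwise flat complex related to it by morphisms that are quasi-isomorphisms modulo $\pi$. The construction inverts the maps $M\to\chi^*\lambda^*M$, so it gives an exact functor on $L_{\mathcal O}(\mathcal P)$ and on $L(\mathcal P)$.

When $M$ carries a connection, the rule $\nabla(b\otimes x)=db\otimes x+b\otimes\nabla x$ extends by continuity and makes $\rho_{\mathcal Y}M$ a complex of $\mathcal D_{\mathcal Y}$-modules. This applies to $M\in L(\mathcal P)$, and also to a single complex of level $m$.

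**Proposition 1.2.2.** *If $V$ is affinoid and $q(V)\subset\mathfrak U_K$ with $\mathfrak U$ affine, then*
$$R\Gamma(V,\rho_{\mathcal Y}M)=\varinjlim_m\big(\mathcal O(V)^\circ\,\widehat\otimes^L_{\mathcal O(\mathfrak U)}R\Gamma(\mathfrak U,M^{(m)})\big)_{\mathbb Q}.$$

*Proof.* Over $\mathfrak U$, we can take $Q$ to be induced from a resolution of $R\Gamma(\mathfrak U,M)$ by systems of free $\mathcal O(\mathfrak U)$-modules. Each term of the complex in 1.2.1 is then a sequential colimit of presheaves $V\mapsto c_0(I,\mathcal O(V))$.

By Tate's theorem and the open mapping theorem, the augmented Čech complex of $\mathcal O$ for a finite affinoid cover is strictly exact. So it remains exact after applying $c_0(I,-)$. The terms are therefore sheaves, acyclic on affinoids. As affinoids have finite cohomological dimension, the formula follows. ∎

Thus $\rho_{\mathcal Y}M$ is bounded, $\rho_{\mathcal Y}$ commutes with the sums of 1.1.3, and
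$$\varinjlim M\simeq R\mathrm{sp}_*\rho M.\tag{1.2.2.1}$$
By 1.1.2, $\rho$ is conservative when $\mathcal P$ is affine.

**1.2.3.** Tensor products and inverse images of the complexes $Q$ are again termwise flat, and they compute $M\otimes N$ and $f^*M$ modulo $\pi$. We obtain natural morphisms
$$\rho M\otimes^L\rho N\to\rho(M\otimes N),\qquad Lq^*\rho M\to\rho_{\mathcal Y}M.\tag{1.2.3.1}$$
If $q$ factors through $f_K:\mathcal P'_K\to\mathcal P_K$, we also obtain a morphism $\rho_{\mathcal Y}M\to\rho_{\mathcal Y}f^*M$, which is an isomorphism by 1.2.2. All these morphisms are horizontal and compatible with composition.

### 1.3. Localization

In 1.3.1 and 1.3.2, $\mathcal P=\mathrm{Spf}\,A$ and we work in $L_{\mathcal O}(\mathcal P)$. A *Laurent domain* $\Omega\subset\mathcal P_K$ is defined by finitely many inequalities $|h|\le1$ or $|h|\ge1$ with $h\in A_K$. Put $M\langle\Omega\rangle=\mathcal O(\Omega)^\circ\otimes M$.

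**Lemma 1.3.1.** *If $j$ is the inclusion of $q^{-1}(\Omega)$, then $\rho_{\mathcal Y}(M\langle\Omega\rangle)=Rj_*j^{-1}\rho_{\mathcal Y}M$.*

*Proof.* By 1.2.2, it suffices to show that
$$\mathcal O(V)^\circ\,\widehat\otimes^L_A\,\mathcal O(\Omega)^\circ\to\mathcal O(V\cap q^{-1}\Omega)^\circ$$
is an isogeny for every smooth affinoid $V$ over $\mathcal P_K$. By induction we may assume that there is a single inequality.

Put $a=u-h$ or $a=1-hu$, according to its direction. Multiplication by $a$ is injective on $\mathcal O(V)\langle u\rangle$, with cokernel $\mathcal O(V\cap q^{-1}\Omega)$. For $V=\mathcal P_K$, this says that $\mathcal O(\Omega)^\circ$ is isogenous to the cone of $p^na$ on $A\langle u\rangle$, for $n$ large. For general $V$, it then gives the assertion. ∎

Let $\mathcal G$ be a vector bundle on $\Omega$ and $\Lambda\subset\Gamma(\Omega,\mathcal G)$ an open bounded $A$-submodule. Up to isogeny, $\Lambda$ is a summand of some $(\mathcal O(\Omega)^\circ)^n$. Therefore
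$$\rho\Lambda\simeq j_*\mathcal G=Rj_*\mathcal G.\tag{1.3.1.1}$$

**1.3.2.** For $h\in A_K$ and $n\ge1$, put
$$V_n=\{|h^n|\le|\pi|\},\qquad U_n=\{|h^n|\ge|\pi|\},\qquad W(h)=\bigcup_nV_n.$$
The $V_n$ increase and the $U_n$ decrease. Moreover $U_n\cup V_n=\mathcal P_K$ and $U_{n+1}\cap V_n=\emptyset$.

Let $G_n=[A\to\mathcal O(U_n)^\circ]$, in degrees $0$ and $1$, and let $G(h)$ be the system $(G_{m+1})_m$. By 1.3.1, $\rho_{\mathcal Y}(G_n\otimes M)$ vanishes over $U_n$, and maps isomorphically to $\rho_{\mathcal Y}M$ over $V_l$ for $l<n$. In the limit,
$$\rho_{\mathcal Y}(G(h)\otimes M)=(\rho_{\mathcal Y}M)_{q^{-1}W(h)}.\tag{1.3.2.1}$$
If $h\in A$, then $W(h)$ is the tube of $V(h)$. The same argument applies to the complexes in (R2). For any $\mathcal P$, it gives
$$\rho_{\mathcal Y}(\Gamma^\dagger_YM)=(\rho_{\mathcal Y}M)_{q^{-1}]Y[}.\tag{1.3.2.2}$$

**1.3.3.** Let $j:\mathcal P'\to\mathcal P$ be an open immersion. The functor $Rj_*$ preserves quasi-coherence and commutes with $\chi^*\lambda^*$, so it is right adjoint to restriction. Given a finite affine cover $(\mathcal P_i)$, every $N$ is a successive extension of shifts of the objects $Rj_{I*}(N|_{\mathcal P_I})$ attached to the intersections $\mathcal P_I$. In particular, $\rho$ is conservative for every $\mathcal P$.

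The map $\rho Rj_*\to Rj_{K*}\rho$ is an isomorphism. By the dévissage just described, it suffices to treat $\mathcal P'$ affine. Then it follows from 1.2.2, since $\mathcal O(V)^\circ\widehat\otimes^L_{\mathcal O(\mathfrak U)}\mathcal O(\mathfrak U\cap\mathcal P')$ is a ring of definition of $V\cap\mathcal P'_K$.

## 2. The functor $\mathrm{Sp}$ attaching an arithmetic $\mathcal D$-module to a constructible isocrystal

### 2.1. Comparison of morphisms: the $\mathcal O$-linear case

**Definition 2.1.1.** An object $M$ of $L_{\mathcal O}(\mathcal P)$, resp. $L(\mathcal P)$, is *analytic* if
$$\rho:\mathrm{Hom}(M,N)\to\mathrm{Hom}(\rho M,\rho N)$$
is bijective for every $N$. The right side is taken in $D(\mathcal O_{\mathcal P_K})$, resp. $D(\mathcal D_{\mathcal P_K})$.

Analytic objects form a triangulated subcategory, stable under the sums of 1.1.3.

In the rest of 2.1, $\mathcal P=\mathrm{Spf}\,A$ and we work in $L_{\mathcal O}(\mathcal P)$. The object $A$ is analytic, because both sides equal $\varinjlim H^0(N^{(m)})_{\mathbb Q}$.

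**Lemma 2.1.2.** *If $\rho M$ vanishes on a Laurent domain $\Omega$, then $\mathrm{Hom}(M,N\langle\Omega\rangle)=0$ and $\mathrm{Hom}(\rho M,\rho(N\langle\Omega\rangle))=0$.*

*Proof.* The second assertion follows from 1.3.1 by adjunction. By 1.3.1 and conservativity, $M\langle\Omega\rangle=0$ and $N\langle\Omega\rangle\to N\langle\Omega\rangle\langle\Omega\rangle$ is invertible. Hence every morphism $M\to N\langle\Omega\rangle$ factors through $M\langle\Omega\rangle=0$. ∎

**Proposition 2.1.3.** *If $M$ is analytic, so is $G(h)\otimes M$.*

*Proof.* Fix $N$. With the notation of 1.3.2, put
$$M_n=G_n\otimes M,\qquad H_n=\mathrm{Hom}(M_n,N),\qquad H_{n,l}=\mathrm{Hom}(M_n,N\langle V_l\rangle).$$
The following two claims hold for these groups, and also for the corresponding groups after applying $\rho$.

(a) *The map $H_n\to H_{n,n}$ is bijective.* Let $N'$ be the fibre of $N\to N\langle V_n\rangle$. Then $\rho N'$ vanishes on $V_n$. Since $U_n\cup V_n=\mathcal P_K$, Lemma 1.3.1 and conservativity give $N'\simeq N'\langle U_n\rangle$. As $\rho M_n$ vanishes on $U_n$, Lemma 2.1.2 applies.

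(b) *The map $\mathrm{Hom}(M,N\langle V_n\rangle)\to H_{n+1,n}$ is bijective.* The cone of $M_{n+1}\to M$ is $M\langle U_{n+1}\rangle$, whose rigidification vanishes on $V_n$. Again 2.1.2 applies.

By (a), the transition map $H_{n+1}\to H_n$ factors as
$$H_{n+1}\to H_{n+1,n}\to H_{n,n}\simeq H_n,$$
compatibly with $\rho$. By (b) and the hypothesis on $M$, the map $\rho$ is bijective on $H_{n+1,n}$. So $\rho$ induces a pro-isomorphism from $(\mathrm{Hom}(M_n,N))_n$ to $(\mathrm{Hom}(\rho M_n,\rho N))_n$. It is therefore bijective on $\varprojlim$ and on $\varprojlim^1$.

By 1.1.2, $G(h)\otimes M$ is a homotopy colimit of the $M_n$. The functor $\rho$ preserves the triangle defining this homotopy colimit, so it gives a morphism between the two Milnor exact sequences. The result follows by applying the above to $N$ and $N[-1]$. ∎

Let $\mathcal T$ be the smallest strictly full triangulated subcategory of $L_{\mathcal O}(\mathcal P)$ which contains $A$ and is stable under the functors $G(h)\otimes-$ and under sums of bounded sequences.

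**Corollary 2.1.4.** *Every $M\in\mathcal T$ is analytic, and the morphisms (1.2.3.1) are isomorphisms for such $M$ and for all $N$ and $q$.*

*Proof.* The first assertion follows from 2.1.3. The second holds for $A$ and is stable under cones and sums. By (1.3.2.1), replacing $M$ by $G(h)\otimes M$ applies $(-)_{W(h)}$, resp. $(-)_{q^{-1}W(h)}$, to both sides. ∎

Call a complex *$\mathcal O$-constructible* if it lies in the triangulated subcategory of $D^b(\mathcal O_{\mathcal P_K})$ generated by the $E_!$, for $Y\subset P$ locally closed and $E$ a finite locally free $\mathcal O_{]Y[}$-module.

**Proposition 2.1.5.** *Let $F$ be $\mathcal O$-constructible.*

1. *There is $M\in\mathcal T$ with $\rho M\simeq F$.*
2. *If a morphism $F\to\rho N$ induces an isomorphism on $R\Gamma(\mathcal P_K,-)$, then it is an isomorphism and $N\in\mathcal T$.*

*Proof.* (1) By 2.1.4, the essential image $\rho(\mathcal T)$ is triangulated. It is stable under the functors $(-)_{W(h)}$.

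It also contains the colimit of any sequence of *sheaves* $F_n=\rho M_n$ that it contains. Indeed, let $c$ be the cohomological dimension of $\mathcal P_K$. By 1.2.2 and 1.1.2, $M_n\simeq\tau_{[0,c]}M_n$, so the sequence $(M_n)$ is bounded. The transition maps lift by 2.1.4, and we take the homotopy colimit. Taking colimits along idempotents, we see that $\rho(\mathcal T)$ contains the direct summands of its sheaves.

After stratifying, we may assume that $F=E_!$ and $Y=V(f_1,\dots,f_r)\setminus V(g)$. The opens $W_n=\bigcap_iW(f_i^n/\pi)$ increase, and their union is the tube of $V(f_1,\dots,f_r)$. Hence $F=\varinjlim F_{W_n}$.

Fix $n$. By quasi-compactness, over $\{|f_i^n|\le|\pi|\ \forall i\}$ the module $E$ comes from a vector bundle on the affinoid subdomain $\{|g|\ge\mu\}$, for some $\mu<1$. This bundle is a summand of a finite free one. So $F_{W_n}$ is a summand of a finite sum of copies of $(\mathcal O_{\mathcal P_K})_{W_n\setminus W(g)}$, which lies in $\rho(\mathcal T)$.

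(2) Write $F=\rho M$ with $M\in\mathcal T$. The morphism lifts to $M\to N$, which is invertible by 1.2.2 and 1.1.2. ∎

### 2.2. Comparison of morphisms: the $\mathcal D$-linear case

**Proposition 2.2.1.** *Let $\mathcal P$ be arbitrary. If $M\in L(\mathcal P)$ and $\rho M$ is $\mathcal O$-constructible, then $M$ is analytic in $L(\mathcal P)$, and the morphisms (1.2.3.1) are isomorphisms.*

*Proof.* By 1.3.3 and adjunction, we may assume that $\mathcal P=\mathrm{Spf}\,A$ has coordinates, with derivations $\partial_1,\dots,\partial_d$. By 2.1.5, the object of $L_{\mathcal O}(\mathcal P)$ underlying $M$ lies in $\mathcal T$. This gives the last assertion.

Let $S$ and $S_K$ be the Koszul complexes of right multiplication by the $\partial_i$ on $\widehat D^{(\bullet)}$ and on $\mathcal D_{\mathcal P_K}$. These are the Spencer complexes. The augmentation $S_K\to\mathcal O_{\mathcal P_K}$ is a quasi-isomorphism. So is $\varinjlim S\to A_{\mathbb Q}$ [Be00, 4.3], whence $S\simeq A$ in $L(\mathcal P)$ by 1.1.2.

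The map $1\mapsto1$ gives a morphism of complexes $S_K\to\rho S$, compatible with the augmentations. For each brutal truncation $\sigma$, we deduce a map
$$\beta_\sigma:\mathrm{Hom}(\sigma S\otimes M,N)\to\mathrm{Hom}_{\mathcal D_{\mathcal P_K}}(\sigma S_K\otimes\rho M,\rho N).$$
These maps are compatible with the long exact sequences of the brutal filtration. For the whole complex, $\beta$ is the map of 2.1.1. By the five lemma, it suffices to treat the single term $\widehat D^{(\bullet)}$.

By the transposition isomorphism [Be00, 1.3.1], applied modulo $\pi$, the map $x\mapsto1\otimes x$ identifies $\widehat D^{(\bullet)}\otimes M$, with its diagonal action, with the complete $\widehat D^{(\bullet)}$-module induced from $M$. The same holds for $\mathcal D_{\mathcal P_K}\otimes\rho M$. Induction is left adjoint to the forgetful functor, and this adjunction passes to $L(\mathcal P)$ because the forgetful functor commutes with $\chi^*\lambda^*$. So the map in question is
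$$\rho:\mathrm{Hom}_{L_{\mathcal O}(\mathcal P)}(M,N)\to\mathrm{Hom}_{\mathcal O_{\mathcal P_K}}(\rho M,\rho N),$$
which is bijective by 2.1.4. ∎

### 2.3. Construction of $\mathrm{Sp}$

**Proposition 2.3.1.** *Suppose that $\mathcal P=\mathrm{Spf}\,A$ has coordinates. Let $X=V(f_1,\dots,f_r)$, $Y=X\setminus V(g)$ and $E\in\mathrm{Isoc}^\dagger(Y,X/K)$. Then there is $M\in L(\mathcal P)$ with $\rho M\simeq E_!$ as $\mathcal D_{\mathcal P_K}$-modules.*

*Proof.* Extend $E$ to a vector bundle with connection on a strict neighbourhood of $]Y[$. All radii below are taken in $p^{\mathbb Q}$. Put
$$\delta_m=|p|^{1/p^{m+1}},\qquad[X]_m=\{|f_i|\le\delta_m\ \forall i\},$$
and choose $\eta_m$ with $|p|^{1/(p^m(p-1))}<\eta_m<\delta_m$.

*Step 1: lattices.* The tube of the diagonal in $\mathcal P_K^2$ is $\mathcal P_K$ times an open unit polydisc, with coordinates $\xi_i$. On it, $|p_2^*a-p_1^*a|\le\max|\xi_i|$ for $a\in A$.

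Let $\Omega=[X]_m\cap\{|g|\ge\mu\}$ with $\mu>\eta_m$. Both projections map $\Omega\times\{|\xi_i|\le\eta_m\}$ into $\Omega$. For $\mu$ close to $1$, the bundle $E$ is defined on $\Omega$ and $\epsilon$ is defined on this product. The map
$$e\mapsto\epsilon(p_2^*e)=\sum_{\underline k}\underline\partial^{[\underline k]}(e)\,\underline\xi^{\underline k}$$
is continuous, so $\|\underline\partial^{[\underline k]}\|\le C\eta_m^{-|\underline k|}$ on $\Gamma(\Omega,E)$.

The ring $D^{(m)}$ has the $A$-basis $\prod_i\lfloor k_i/p^m\rfloor!\,\underline\partial^{[\underline k]}$. By the choice of $\eta_m$, it acts by uniformly bounded operators. Hence
$$\{e:\|\theta e\|\le1\text{ for all }\theta\in D^{(m)}\}$$
is an open bounded $\widehat D^{(m)}$-submodule of $\Gamma(\Omega,E)$.

Choose $\mu_m$ increasing to $1$ such that this works at level $m$ for all $\mu_m\le\mu<1$. For $n\ge m$, let $\Lambda_{m,n}$ be the lattice of level $m$ so obtained on $[X]_m\cap\{|g|\ge\mu_n\}$.

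*Step 2: transition maps.* Put $M_m=\mathbf 1_X^{(m)}\otimes\Lambda_{m,m}$. These complexes are uniformly bounded. Restriction of sections gives morphisms in $D^b(\widehat D^{(m)})\otimes\mathbb Q$:
$$M_m\to\mathbf 1_X^{(m)}\otimes\Lambda_{m,m+1}\xleftarrow{\ \alpha\ }\mathbf 1_X^{(m)}\otimes\Lambda_{m+1,m+1}\to M_{m+1}.$$

By (R2) and 1.3.1, $\rho(\mathbf 1_X^{(m)}\otimes N)$ vanishes on each $\{|f_i|\ge\delta_m\}$, and on every open where $\rho N$ vanishes. By (1.3.1.1), the map $\rho\Lambda_{m+1,m+1}\to\rho\Lambda_{m,m+1}$ is an isomorphism on $[X]_m$. So $\rho\alpha$ is an isomorphism everywhere, and $\alpha$ is an isogeny.

Inverting $\alpha$ and multiplying by a power of $p$, we get a morphism $M_m\to M_{m+1}$ in $D^b(\widehat D^{(m)})$. Replace each $M_m$ by a projective resolution and realize these morphisms by maps of complexes. This defines an object $M\in L(\mathcal P)$.

*Step 3: rigidification.* We have $\mathcal H^i\rho M=\varinjlim\mathcal H^i\rho M_m$, and the powers of $p$ can be removed by rescaling. All the $\rho M_m$ vanish outside $]X[$.

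On $[X]_l$ and for $m>l$, the augmentation $\mathbf 1_X^{(m)}\to A$ identifies $\rho M_m$ horizontally with $j_{m*}E$, where $j_m$ is the inclusion of $\{|g|\ge\mu_m\}$. The transition maps become the restriction maps, and the identifications do not depend on $l$. Thus $\rho M$ restricts to $j^\dagger E$ on $]X[$. ∎

**Theorem 2.3.2.** *The functor $\rho$ is an equivalence from the full subcategory of those $M\in L(\mathcal P)$ with $\rho M\in D^b_{\rm cons}(\mathcal P)$ onto $D^b_{\rm cons}(\mathcal P)$. Its quasi-inverse $\mathrm{Sp}$ satisfies $\varinjlim\mathrm{Sp}\,F\simeq R\mathrm{sp}_*F$, and*
$$\mathrm{Hom}(\mathrm{Sp}\,F,N)=\mathrm{Hom}(F,\rho N)\quad\text{for every }N\in L(\mathcal P).$$

*Proof.* By 2.2.1 and (1.2.2.1), only essential surjectivity remains. The essential image is triangulated, since the functor is fully faithful. If $\mathcal P$ is affine with coordinates, it contains generators of $D^b_{\rm cons}(\mathcal P)$ by 2.3.1.

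In general, we use induction on the number of such opens needed to cover $\mathcal P$. Write $\mathcal P=\mathcal P_1\cup\mathcal P_2$ with $F|_{\mathcal P_{i,K}}\simeq\rho M_i$. By full faithfulness, the restrictions of $M_1$ and $M_2$ to $\mathcal P_1\cap\mathcal P_2$ are identified with one object $M_{12}$, compatibly with these isomorphisms. Let $M$ be the fibre of the difference map
$$Rj_{1*}M_1\oplus Rj_{2*}M_2\to Rj_{12*}M_{12}.$$
By 1.3.3 and the Mayer–Vietoris triangle of $F$, we have $\rho M\simeq F$. ∎

For an overconvergent isocrystal $E$, we write $\mathrm{Sp}\,E$ for $\mathrm{Sp}(E_!)$.

## 3. Commutation of $\mathrm{Sp}$ with inverse images and comparison with the smooth case

### 3.1. Tensor products, local cohomology and inverse images

**Proposition 3.1.1.** *For $f:\mathcal P'\to\mathcal P$ and $Y\subset P$ locally closed, there are canonical isomorphisms*
$$\mathrm{Sp}(F\otimes^LF')\simeq\mathrm{Sp}\,F\otimes\mathrm{Sp}\,F',\qquad\mathrm{Sp}(Lf_K^*F)\simeq f^*\mathrm{Sp}\,F,\qquad\mathrm{Sp}(F_{]Y[})\simeq\Gamma^\dagger_Y\mathrm{Sp}\,F.$$
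*The first makes $\mathrm{Sp}$ symmetric monoidal, and the second is transitive in $f$.*

*Proof.* The three operations preserve the generators $E_!$, which are flat, so they preserve $D^b_{\rm cons}$. By 2.2.1, 1.2.3 and (1.3.2.2), the functor $\rho$ has the corresponding properties on the essential image of $\mathrm{Sp}$. Apply 2.3.2. ∎

**Corollary 3.1.2.** *Let $f_0:P'\to P$ induce a morphism of pairs $a:(Y',X')\to(Y,X)$. Then $\mathrm{Sp}(a^*E)\simeq\Gamma^\dagger_{Y'}f_0^*\mathrm{Sp}\,E$, functorially in $E$.*

*Proof.* Let $\gamma:P'\to P'\times P$ be the graph of $f_0$. By the definition of $a^*$, one has $p_1^*a^*E\simeq p_2^*E$ on the tube of $\gamma(Y')$. So 3.1.1 gives
$$\Gamma^\dagger_{\gamma(Y')}\,p_1^*\,\mathrm{Sp}(a^*E)\simeq\Gamma^\dagger_{\gamma(Y')}\,p_2^*\,\mathrm{Sp}\,E.$$
Now apply $\gamma^*$. ∎

Suppose that a power of Frobenius is lifted to an automorphism of $\mathcal V$. Transport of structure, followed by 3.1.2 for the relative Frobenius, shows that $\mathrm{Sp}$ commutes with Frobenius on $\mathrm{Isoc}^\dagger(Y,X/K)$.

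### 3.2. The smooth case

**Lemma 3.2.1.** *Let $M\in L(\mathcal P)$. Suppose that $\rho M=E_!$, where $E$ is a finite locally free $\mathcal O_{]Y[}$-module. Then the connection on $E$ is overconvergent, and so $M\simeq\mathrm{Sp}\,E$.*

*Proof.* Let $\Delta$ be the diagonal of $\mathcal P^2$. By (R2), $\Gamma^\dagger_\Delta p_i^*M\simeq\Delta_+\Delta^!p_i^*M$ is independent of $i=1,2$. Applying $\rho$ and 2.2.1, we get a horizontal isomorphism $\epsilon:p_2^*E\to p_1^*E$ on $]Y[_{\mathcal P^2}$.

Composing with $p_1^*(\Delta^*\epsilon)^{-1}$, we may assume that $\Delta^*\epsilon=\mathrm{id}$. In characteristic zero, a horizontal morphism on the formal neighbourhood of the diagonal is determined by its restriction to the diagonal. So $\epsilon$ induces the Taylor series. ∎

**Lemma 3.2.2.** *Let $T$ be a divisor and $N\in L_{P\setminus T}(\mathcal P)$. Suppose that $\mathcal N=\varinjlim N$ is a coherent $\mathcal O_{\mathcal P}({}^\dagger T)_{\mathbb Q}$-module. Then $E=\mathrm{sp}^*\mathcal N$ is an overconvergent isocrystal and $N\simeq\mathrm{Sp}\,E$. In particular, for $X=P$, the functor $\mathrm{Sp}$ is Berthelot's $\mathrm{sp}_*$.*

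*Proof.* Since $\mathcal N$ has a connection, it is locally projective, $E$ is finite locally free over $j^\dagger\mathcal O_{\mathcal P_K}$, and $R\mathrm{sp}_*E=\mathcal N$ [Be96b, 4.4]. By (1.3.2.2), $\rho N$ is a complex of $j^\dagger\mathcal D_{\mathcal P_K}$-modules. Adjunction and (1.2.2.1) give a horizontal morphism $E\to\rho N$, which becomes an isomorphism after $R\mathrm{sp}_*$. It is an isomorphism by 2.1.5(2), applied on affine opens. We conclude by 3.2.1. ∎

**Proposition 3.2.3.** *If $X$ is smooth of codimension $c$ and $T\cap X$ is a divisor of $X$, then $\mathrm{Sp}\,E[c]\simeq\mathrm{sp}_{X\hookrightarrow\mathcal P,T,+}E$, functorially in $E$.*

*Proof.* Put $M=\mathrm{Sp}\,E$, and let $u$ be a local lifting of $X\hookrightarrow P$. By 3.1.1 and 3.2.2,
$$u^!M[c]=u^*M\simeq\mathrm{sp}_*u_K^*E.$$
Locally $M\simeq u_+u^!M$, so $M[c]$ is a $T$-coherent module with support in $X$.

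By [Ca09, 2.5.4], such a module is determined by its inverse images $u^!$, glued by the isomorphisms $\tau$. The module $\mathrm{sp}_{X\hookrightarrow\mathcal P,T,+}E$ is defined by gluing the $\mathrm{sp}_*u_K^*E$ by Taylor isomorphisms. It therefore suffices to prove
$$\rho(\tau_{v,v'})=(v,v')_K^*\epsilon$$
for two morphisms $v,v':\mathfrak X'\to\mathcal P$ with the same reduction.

By 2.3.2, there is $\phi:\Gamma^\dagger_\Delta p_2^*M\to\Gamma^\dagger_\Delta p_1^*M$ with $\rho\phi=\epsilon$. Put $w=(v,v')$ and $w'=(v,v)$. These have the same reduction, which factors through the diagonal. The isomorphism $\tau_{w',w}$ is the identity on $p_1^*M$ and is $\tau_{v,v'}$ on $p_2^*M$. Its naturality gives $w'^*\phi\circ\tau_{v,v'}=w^*\phi$. Finally, $\rho(w'^*\phi)=\mathrm{id}$ and $\rho(w^*\phi)=w_K^*\epsilon$. ∎

## 4. Coherence, essential image and duality

From now on $X\subset P$ is any closed subscheme, $T$ is a divisor of $P$, and $Y=X\setminus T$. Replacing $X$ by the reduced closure of $Y$ changes neither $\mathrm{Isoc}^\dagger(Y,X/K)$ nor $L_Y(\mathcal P)$.

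### 4.1. Coherence and full faithfulness

**Theorem 4.1.1.** *For $E\in\mathrm{Isoc}^\dagger(Y,X/K)$, the complex $M=\mathrm{Sp}\,E$ is $T$-overcoherent.*

*Proof.* We use induction on $\dim Y$. By 3.1.1, $M\in L_Y(\mathcal P)$, and $\Gamma^\dagger_ZM=\mathrm{Sp}(E|_{Z\cap Y})$ for $Z$ closed. By the Mayer–Vietoris triangles and (R4), we may assume that $\mathcal P$ is affine, $X$ is integral and $Y$ is dense in $X$.

By de Jong's theorem [dJ96], there are $f$, $X'$, $T_1\supset T$ and $Y_1$ as in (R5). By 3.1.1 and 3.2.3, $\Gamma^\dagger_{X'}f^!M$ is a shift of the module attached to an isocrystal in the smooth case. So it is $f^{-1}(T)$-overcoherent. By (R4) and the projection formula,
$$\Gamma^\dagger_{Y_1}f_+\Gamma^\dagger_{X'}f^!M\simeq M\otimes f_+\Gamma^\dagger_{X'}f^!\mathbf 1_{Y_1}$$
is $T$-overcoherent. By (R5), it has $\Gamma^\dagger_{Y_1}M$ as a direct summand.

The complex $\Gamma^\dagger_{X\cap T_1}M$ is $T$-overcoherent by induction. The localization triangle concludes the proof. ∎

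**Theorem 4.1.2.** *For $E,E'\in\mathrm{Isoc}^\dagger(Y,X/K)$ and $i\in\mathbb Z$,*
$$\mathrm{Hom}_{D^b_{\rm coh}(\mathcal D^\dagger_{\mathcal P}({}^\dagger T)_{\mathbb Q})}(\mathrm{Sp}\,E,\mathrm{Sp}\,E'[i])=H^i\big(]Y[,\,E^\vee\otimes E'\otimes\Omega^\bullet\big).$$

*Proof.* By 4.1.1, (R3) and 2.3.2, the left side is $\mathrm{Hom}_{\mathcal D_{\mathcal P_K}}(E_!,E'_![i])$. Extension by zero from a locally closed subset is fully faithful on derived categories. So this group is $\mathrm{Ext}^i_{\mathcal D_{]Y[}}(E,E')$, which the Spencer resolution of $E$ identifies with the right side. ∎

The right side is $H^i_{\rm rig}((Y,X)/K,E^\vee\otimes E')$, the usual rigid cohomology of $Y$ when $X$ is proper. The case $i=0$ is full faithfulness. By 3.1.2, full faithfulness also holds for $F$-isocrystals.

**Remark 4.1.3.** For singular $Y$, the complex $\mathrm{Sp}\,E$ need not be a shifted module. If $X$ is the union of two planes in $\mathbb A^4$ meeting in a point, the Mayer–Vietoris triangle shows that $\mathbf 1_X$ has cohomology in degrees $2$ and $3$.

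### 4.2. The essential image

**Theorem 4.2.1.** *An object $M\in L_Y(\mathcal P)$ is of the form $\mathrm{Sp}\,E$ with $E\in\mathrm{Isoc}^\dagger(Y,X/K)$ if and only if it satisfies the following condition.*

$(*)$ *For every $v:\mathfrak X'\to\mathcal P$ such that $v(X')\subset X$ and $T'=v^{-1}(T)$ is a divisor, $\varinjlim v^*M$ is a coherent $\mathcal O_{\mathfrak X'}({}^\dagger T')_{\mathbb Q}$-module, placed in degree $0$.*

*Proof.* Necessity follows from 3.1.1 and 3.2.2. Conversely, assume $(*)$. The complex $\rho M$ vanishes outside $]Y[$. By 3.2.1, it suffices to show that its restriction to $]Y[$ is a finite locally free module. We may assume that $\mathcal P$ is affine, $T=V(g)$, and $Y$ is dense in $X$.

*Step 1: an alteration.* Let $f:\mathcal P'=\widehat{\mathbb P}^n_{\mathcal P}\to\mathcal P$ be the projection, and let $X'\subset P'$ be a disjoint union of smooth alterations of the components of $X$. Put $M'=\Gamma^\dagger_{X'}f^*M$ and $Y'=X'\setminus f^{-1}(T)$.

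Let $u$ be a local lifting of $X'\hookrightarrow P'$. By $(*)$ and 3.2.2, $u^*M'$ is the specialization of an overconvergent isocrystal. Locally $M'\simeq u_+u^!M'$. So 3.2.3 shows that $\rho M'=E'_!$, with $E'$ finite locally free on $]Y'[$.

*Step 2: a local section.* Let $x\in\,]Y[$ be a point of rank one, with completed residue field $\mathcal H(x)$. Consider the Laurent domains $V$ whose defining inequalities are strict at $x$. They contain all specializations of $x$, and they form a basis of neighbourhoods of $x$ in the Berkovich space. The union of the images of the rings $\mathcal O(V)$ is dense in $\mathcal H(x)$.

Since $X'\to X$ is surjective, the reduction of $x$ lifts to $X'$ over the residue field of some finite extension $\mathcal H'=\mathcal H(x)[z]/(b)$. Lift the homogeneous coordinates of this point to the valuation ring of $\mathcal H'$, one of them being $1$.

By Krasner's lemma and density, we may assume that the monic polynomial $b$ and these coordinates have coefficients in some $\mathcal O(V)$, and that the discriminant of $b$ is invertible on $V$. The algebra $\mathcal O(V)[z]/(b)$ then defines a finite étale cover $r:V'\to V$ with a single point $x'$ above $x$. The coordinates define a $\mathcal P_K$-morphism $s:V'\to\mathcal P'_K$ with $s(x')\in\,]X'[$.

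In the Berkovich space of $V'$, the complement of $s^{-1}(]X'[)$ is compact, and its image does not contain $x$. After shrinking $V$, we therefore have $s(V')\subset\,]X'[$.

*Step 3: descent.* By 1.2.3, (1.3.2.2) and 2.2.1,
$$\rho_{V'}M\simeq\rho_{V'}f^*M\simeq\rho_{V'}M'\simeq s^*E'_!.$$
By quasi-compactness, this sheaf is $\varinjlim_{\mu\to1}j_{\mu*}\mathcal G$, where $j_\mu$ is the inclusion of $V'\cap\{|g|\ge\mu\}$ and $\mathcal G$ is a vector bundle on one of these affinoids. Hence $Rr_*\rho_{V'}M=(r_*\mathcal G)_{]Y[\cap V}$, which is finite locally free on $]Y[\,\cap\,V$.

On the other hand, 1.2.2 gives $Rr_*\rho_{V'}M\simeq(\rho M|_V)^{\deg b}$. So $\rho M$ is finite locally free on $]Y[\,\cap\,V$. Every point of $]Y[$ is a specialization of a point of rank one, so these opens $V$ cover $]Y[$. ∎

For $Y$ smooth, recall that $\mathrm{Isoc}^{\dagger\dagger}(\mathcal P,T,X/K)$ is the category of $T$-overcoherent modules with support in $X$ whose restriction to $\mathcal P\setminus T$ is attached to a convergent isocrystal on $Y$ [Ca15, §1].

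**Corollary 4.2.2.** *A $T$-overcoherent complex $M$ with support in $X$ comes from $\mathrm{Isoc}^\dagger(Y,X/K)$ if and only if its restriction to $\mathcal P\setminus T$ comes from a convergent isocrystal on $Y$. If $Y$ is smooth of codimension $c$, the essential image of $E\mapsto\mathrm{Sp}\,E[c]$ is $\mathrm{Isoc}^{\dagger\dagger}(\mathcal P,T,X/K)$.*

*Proof.* The condition is clearly necessary. If it holds, then for $v$ as in $(*)$ the complex $v^*M$ is $T'$-coherent by (R4), and outside $T'$ it is an $\mathcal O_{\mathbb Q}$-coherent module. So $(*)$ holds by (R3).

The second assertion follows from the first, together with 4.1.1 and 3.2.3. Indeed, by (R3), a $T$-coherent complex is concentrated in degree $0$ as soon as it is so outside $T$. ∎

An object $M\in L(\mathcal P)$ is *devissable* if $P$ has a stratification by smooth subschemes $Y_i=X_i\setminus T_i$, with $X_i$ closed and $T_i$ a divisor, such that each $\Gamma^\dagger_{Y_i}M$ is $T_i$-coherent with cohomology in $\mathrm{Isoc}^{\dagger\dagger}(\mathcal P,T_i,X_i/K)$ [Ca15].

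**Theorem 4.2.3.** *The essential image of $\mathrm{Sp}:D^b_{\rm cons}(\mathcal P)\to L(\mathcal P)$ is the category of devissable complexes.*

*Proof.* The essential image is triangulated, and it contains all the categories $\mathrm{Isoc}^{\dagger\dagger}$ by 4.2.2. So it contains the devissable complexes.

Conversely, let $F$ be constructible. The complement of a dense affine open of $P$ is a divisor. We can therefore choose a stratification as above, with $Y_i$ connected of codimension $c_i$, such that the $\mathcal H^nF$ restrict to overconvergent isocrystals $E_{n,i}$ on the strata.

By 3.1.1, $\Gamma^\dagger_{Y_i}\mathrm{Sp}\,F$ is a successive extension of the $\mathrm{Sp}\,E_{n,i}[-n]$. By 4.2.2, these are objects of $\mathrm{Isoc}^{\dagger\dagger}(\mathcal P,T_i,X_i/K)$ placed in degree $n+c_i$. They are the graded pieces of the filtration induced by the truncations of $F$, so they give the cohomology of $\Gamma^\dagger_{Y_i}\mathrm{Sp}\,F$. ∎

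Together with 2.3.2 and 3.1.1, this proves Theorem A.

### 4.3. Commutation with the dual functor

Let $\mathbb D_T$ be the $\mathcal D^\dagger_{\mathcal P}({}^\dagger T)_{\mathbb Q}$-linear dual. The following formula extends to arbitrary $X$ the shape of the duality isomorphism in [Ca09, 4.3].

**Proposition 4.3.1.** *There is an isomorphism $\mathbb D_T(\mathrm{Sp}\,E)\simeq\mathrm{Sp}(E^\vee)\otimes\mathbb D_T(\mathbf 1_Y)$, functorial in $E\in\mathrm{Isoc}^\dagger(Y,X/K)$.*

*Proof.* We may assume that $P$ has pure dimension $d$. Write $\mathcal D=\mathcal D^\dagger_{\mathcal P}({}^\dagger T)_{\mathbb Q}$. Let $C$ be $T$-coherent and let $N\in L_{P\setminus T}(\mathcal P)$.

We first note two facts. The map $\mathrm{Hom}(C,N)\to\mathrm{Hom}_{\mathcal D}(\varinjlim C,\varinjlim N)$ is bijective. Also, $\varinjlim$ takes the completed tensor product over $\widehat{\mathcal D}^{(\bullet)}_{\mathcal P}(T)$ of a coherent complex of right modules with $N$ to the tensor product over $\mathcal D$. Both statements are local on $\mathcal P$, the first by 1.3.3. By perfectness (R3), they reduce to the case of the free module of rank one, where they are clear.

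At each level there is the standard isomorphism exchanging the tensor products over functions and over differential operators. After completion and passage to the limit, it gives the second isomorphism in
$$\begin{aligned}\mathrm{Hom}(\mathbb D_TC,N)&\simeq H^{-d}\big(\mathcal P,(\omega_{\mathcal P}\otimes\varinjlim C)\otimes^L_{\mathcal D}\varinjlim N\big)\\&\simeq H^{-d}\big(\mathcal P,\omega_{\mathcal P}({}^\dagger T)_{\mathbb Q}\otimes^L_{\mathcal D}\varinjlim(C\otimes N)\big).\end{aligned}$$
Thus $\mathrm{Hom}(\mathbb D_TC,N)$ is a functor of $C\otimes N$.

Put $M=\mathrm{Sp}\,E$. By 4.1.1, $M$ and $\mathbf 1_Y$ are $T$-coherent, and by (R3) their duals lie in $L_Y(\mathcal P)$. By 3.1.1, $\mathrm{Sp}(E^\vee)$ is the dual of $M$ in the monoidal category $L_Y(\mathcal P)$. Hence, for $N\in L_Y(\mathcal P)$,
$$\mathrm{Hom}(\mathbb D_TM,N)\simeq\mathrm{Hom}(\mathbb D_T\mathbf 1_Y,M\otimes N)\simeq\mathrm{Hom}(\mathrm{Sp}(E^\vee)\otimes\mathbb D_T\mathbf 1_Y,N).$$
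We conclude by Yoneda's lemma. ∎

This completes the proof of Theorem B.
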